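\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\eps}{\varepsilon}
\newcommand{\bbR}{\mathbb R}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calG}{\mathcal G}
\newcommand{\calK}{\mathcal K}
\newcommand{\calV}{\mathcal V}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Nonlinear stability of weakly relativistic star clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Static star clusters in general relativity are steady states of the Einstein--Vlasov system. We consider isotropic, compactly supported clusters whose distribution function is non-increasing in the particle energy. In the weakly relativistic regime, we prove that they are nonlinearly stable for all time under spherically symmetric perturbations. This covers the King and polytropic models of small central redshift. We first show that the cluster is a strict local minimizer of the ADM mass among its rearrangements with small momenta, which gives stability as long as the solution obeys a support condition. We then follow the particle trajectories and show that this condition is never lost. The second step needs neither a nearby steady state nor dispersion. It yields global, causally geodesically complete solutions for a general class of nearly Newtonian data.
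\end{abstract}

\tableofcontents

\section{Introduction}

Galaxies and globular clusters are long-lived collections of stars held together by their own gravity, and deciding which of these equilibria survive a perturbation is a basic problem of stellar dynamics. In general relativity, a perturbed cluster might even collapse to a black hole. We study this problem for the spherically symmetric, asymptotically flat Einstein--Vlasov system. With $G=c=1$ and the metric $-e^{2\mu}dt^2+e^{2\lambda}dr^2+r^2d\Omega^2$, it reads
\begin{equation}\label{eq:EV}
\left\{\begin{aligned}
&\partial_tf+e^{\mu-\lambda}\frac vE\cdot\nabla_xf-\left(w\,\partial_t\lambda+e^{\mu-\lambda}E\,\partial_r\mu\right)\frac xr\cdot\nabla_vf=0,\\
&e^{-2\lambda}=1-\frac{2m}r,\qquad \partial_r\mu=e^{2\lambda}\Big(\frac m{r^2}+4\pi rp\Big),\qquad \mu(t,\infty)=0 .
\end{aligned}\right.
\end{equation}
Here $x,v\in\bbR^3$, $r=|x|$, $w=x\cdot v/r$ and $E=\sqrt{1+|v|^2}$. The density $f(t,x,v)\ge0$ is invariant under simultaneous rotations of $x$ and $v$, and
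\[
\rho=\int Ef\,dv,\qquad j=\int wf\,dv,\qquad p=\int\frac{w^2}Ef\,dv,\qquad m(t,r)=4\pi\int_0^rs^2\rho(t,s)\,ds .
\]
The ADM mass is $M=m(t,\infty)$. By a \emph{monotone steady state} we mean a nontrivial, compactly supported function
\begin{equation}\label{eq:steady}
f_*(x,v)=\varphi\big(e^{\mu_*(r)}E\big),\qquad \varphi\ge0\ \text{ bounded and non-increasing},
\end{equation}
where $\lambda_*,\mu_*$ are generated by $f_*$ through the second line of \eqref{eq:EV}. No regularity of $\varphi$ is required.

The stability question goes back to Zel'dovich and Podurets \cite{ZP} and Ipser and Thorne \cite{IT} in the 1960s. One expects clusters of small central redshift to be stable and those of large central redshift to be unstable. This picture is supported by simulations \cite{AR} and has been proved for the linearized system \cite{HR13,HR15,HLR}. Nonlinear stability is recorded as open in the review \cite{Rein}, and we know of no proof for any nontrivial steady state. We obtain the following results.

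\medskip
\noindent\textit{Stability for all time} (Theorem \ref{thm:stab}). Localized spherical perturbations of a weakly relativistic monotone steady state stay close to it forever.

\medskip
\noindent\textit{Absence of collapse} (Theorem \ref{thm:global}). Nearly Newtonian data, gravitationally bound or not, launch global solutions which remain nearly Newtonian.

\subsection{Main results}

For $F,R,P>0$, let $\calD(F,R,P)$ be the set of measurable, spherically symmetric functions $f$ with
\[
0\le f\le F,\qquad \operatorname{supp}f\subset\{|x|\le R,\ |v|\le P\}.
\]

\begin{theorem}[Stability]\label{thm:stab}
For each $A\ge1$ there are $P_0,C>0$ with the following property. Let $f_*\in\calD(F,R,P)$ be a monotone steady state of mass $M_*$, and suppose that
\begin{equation}\label{eq:regime}
P\le P_0,\qquad FR^2P\le A,\qquad RP^2\le AM_* .
\end{equation}
Then for every $f_0\in C^1\cap\calD(F,R,P)$ the solution of \eqref{eq:EV} is global, the spacetime is causally geodesically complete, and for all $t\in\bbR$,
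\begin{equation}\label{eq:main}
\frac{\nrm{f(t)-f_*}_{L^1}}{M_*}+\frac{\nrm{\lambda(t)-\lambda_*}_{L^\infty}+\nrm{\mu(t)-\mu_*}_{L^\infty}}{P^2}\le C\left(\frac{\nrm{f_0-f_*}_{L^1}}{M_*}\right)^{1/2}.
\end{equation}
\end{theorem}

Since $M_*\lesssim FR^3P^3$, the last two conditions in \eqref{eq:regime} express the virial balance $M_*/R\sim P^2$, up to an arbitrary constant. The only smallness assumption is that the stars are slow compared with light. There is no relativistic error term in \eqref{eq:main}, so it gives Lyapunov stability of each fixed $f_*$.

The usual examples come in one-parameter families. Let $\Phi\ge0$ be non-decreasing and vanish on $(-\infty,0]$. For $\kappa>0$, let $f_\kappa=\Phi(1-e^{\mu}E/E_0)$ be the static solution with $\ln E_0-\mu(0)=\kappa$ (see \S\ref{subsec:steady}). The parameter $\kappa$ measures the central redshift. Write $F_\kappa=\sup f_\kappa$, and let $R_\kappa,P_\kappa$ be the radii of its support in $x$ and $v$.

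\begin{corollary}[Small redshift]\label{cor}
Suppose that $s^{-k}\Phi(s)$ has a finite positive limit as $s\downarrow0$, for some $0\le k<7/2$. For each $\Lambda>1$ there are $\kappa_0,C>0$ such that, if $\kappa\le\kappa_0$, the conclusions of Theorem \ref{thm:stab} hold with $f_*=f_\kappa$ and $(F,R,P)=(\Lambda F_\kappa,\Lambda R_\kappa,\Lambda P_\kappa)$.
\end{corollary}

This includes the King model $\Phi(s)=(e^s-1)_+$ and the polytropes $\Phi(s)=s_+^k$.

\begin{remark}\label{rem}
Some restriction on the redshift is to be expected, in view of the linear instability proved in \cite{HLR}. We do not locate the threshold, and we do not treat anisotropic steady states or non-spherical perturbations.
\end{remark}

The proof has two ingredients. The first is a conditional statement, obtained from the conservation laws alone.

\begin{proposition}[Conditional stability]\label{prop:cond}
Given $A,B\ge1$, there are $P_0,C>0$ such that the following holds. Let $f_*$ and $f_0$ satisfy the hypotheses of Theorem \ref{thm:stab} with this $P_0$. If the solution exists on $[0,T)$, where $T\le\infty$, and
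\begin{equation}\label{eq:support}
\operatorname{supp}f(t)\subset\{|v|\le BP\}\qquad\text{for all }t\in[0,T),
\end{equation}
then \eqref{eq:main} holds on $[0,T)$.
\end{proposition}

To see why a condition like \eqref{eq:support} appears, consider the indicator function of $\{|x|<\ell,\ |v|<c\ell^{-1/2}\}$ with $c>0$ small and fixed. Its mass and its $L^1$ norm vanish as $\ell\to0$, while $\sup 2m/r$ does not. Thus a perturbation of negligible mass can change the metric by a fixed amount, and we have to show that the evolution does not produce such a cloud. This is the second ingredient.

\begin{theorem}[Absence of collapse]\label{thm:global}
There are absolute constants $\eps_0,C_0>0$ such that, if $f_0\in C^1\cap\calD(F,R,P)$ and
\begin{equation}\label{eq:eps}
\eps:=P+FR^2P^2\le\eps_0,
\end{equation}
then the solution of \eqref{eq:EV} exists for all $t\in\bbR$ and satisfies
\[
\operatorname{supp}f(t)\subset\{|v|\le C_0\eps\},\qquad \nrm{\lambda(t)}_{L^\infty}+\nrm{\mu(t)}_{L^\infty}\le C_0\eps^2 .
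\]
Moreover, the spacetime is causally geodesically complete.
\end{theorem}

The number $FR^2P$ measures the ratio of potential to kinetic energy. Condition \eqref{eq:eps} allows it to be arbitrarily large, so the theorem applies to gravitationally bound matter.

\subsection{Previous works on stability of star clusters}

For the Newtonian Vlasov--Poisson system, the linear theory starts with Antonov \cite{Ant}. Nonlinear stability was established by Guo and Rein \cite{GR01,GR07}, Guo and Lin \cite{GL}, and Lemou, M\'ehats and Rapha\"el \cite{LMR}, among others, and Lemou \cite{Lem} gave a quantitative version. The special relativistic Vlasov--Poisson system is treated in \cite{HR07}.

For \eqref{eq:EV}, the closest results are those of Had\v zi\'c and Rein \cite{HR13,HR15}. They proved that the second variation of the ADM mass is coercive on linearly dynamically accessible perturbations at small redshift, and deduced linear stability. Had\v zi\'c, Lin and Rein \cite{HLR} found growing modes at large redshift. For the difficulties met by a global minimization approach, see \cite{AK,Rein}.

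Global existence is known for small, dispersing data \cite{RR}, also without symmetry \cite{FJS,LT}, and for outgoing matter \cite{AKR}. The Newtonian limit in \cite{RRN} controls solutions on finite time intervals. A first singularity can only occur at the center \cite{RRS,DR}. None of these results gives global existence near a nontrivial steady state.

Our strategy is taken from the work of Choi and Jeong \cite{CJ} on Kelvin waves of the planar Euler equations. Building on Wan \cite{Wan} and Tang \cite{Tang}, they showed that these vortex patches are strict local energy maximizers in a symmetry class under a support condition, and they propagated that condition along particle trajectories for a long finite time. For later developments in fluids, see \cite{AJY,ACJQ}. We treat each superlevel set of $f$ as a patch in phase space and impose the support condition on the momenta. Because gravity is attractive, the condition can be propagated for all time.

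Several further tools have precedents. Canonical variables for \eqref{eq:EV} appear in \cite{KM}. The reduction to a functional of the potential is in the spirit of \cite{GL,LMR}. Lemma \ref{lem:antonov} is a form of Antonov's inequality, and its proof follows the Hardy-type argument of \cite{LMR}. Near the center we estimate momenta as in the flat space arguments of Horst \cite{Horst} and Glassey and Schaeffer \cite{GS}. Integrating the pointwise matter terms along characteristics by means of the field equations goes back to \cite{RRS}; see also \cite{And}. The main new estimate is Lemma \ref{lem:far}, which controls these terms uniformly in time.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} recalls the Cauchy theory, fixes units, and derives Corollary \ref{cor} from Theorem \ref{thm:stab}. Section \ref{sec:cond} contains the proof of Proposition \ref{prop:cond}, and Section \ref{sec:global} those of Theorems \ref{thm:global} and \ref{thm:stab}. Each of the last two sections opens with an outline.

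\section{Preliminaries}\label{sec:prelim}

\subsection{The Einstein--Vlasov system}\label{subsec:EV}

We use the following theorem of Rein and Rendall \cite{RR}. Every nonnegative, spherically symmetric $f_0\in C^1_c$ with $2m/r<1$ launches a unique regular solution on a maximal interval $[0,T_{\max})$. In particular, $f$ is $C^1$ and constant along characteristics, its support is compact locally uniformly in time, and the remaining Einstein equations hold. One of them is
\begin{equation}\label{eq:mt}
\partial_t\lambda=-4\pi re^{\lambda+\mu}j,\qquad\text{equivalently}\qquad \partial_tm=-4\pi r^2e^{\mu-\lambda}j .
\end{equation}
If $|v|$ is bounded on $\operatorname{supp}f(t)$, uniformly for $t<T_{\max}$, then $T_{\max}=\infty$. By the symmetry $(t,v)\mapsto(-t,-v)$, it suffices to consider $t\ge0$ throughout.

The mass $M$ is conserved by \eqref{eq:mt}. The characteristic flow preserves the measure $e^\lambda dx\,dv$, since
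\[
\partial_te^\lambda+\nabla_x\cdot\Big(e^\mu\frac vE\Big)-\nabla_v\cdot\Big(\big(e^\lambda w\,\partial_t\lambda+e^\mu E\,\partial_r\mu\big)\frac xr\Big)=0 .
\]
Hence the following quantities are conserved as well:
\begin{equation}\label{eq:casimir}
N=\iint e^\lambda f\,dx\,dv,\qquad \iint_{\{f>\alpha\}}e^\lambda\,dx\,dv\quad(\alpha>0).
\end{equation}

\subsection{Newtonian units and steady states}\label{subsec:steady}

Given $R,P>0$, put $\gamma=P^2$ and measure $x,v,f,m$ in the units $R$, $P$, $(R^2P)^{-1}$, $RP^2$, respectively. Then $E=\sqrt{1+\gamma|v|^2}$, the formulas for $\rho,p,m$ are unchanged, and
\begin{equation}\label{eq:scaled}
e^{-2\lambda}=1-\frac{2\gamma m}r,\qquad \mu'=\gamma e^{2\lambda}\Big(\frac m{r^2}+4\pi\gamma rp\Big),\qquad (\lambda+\mu)'=4\pi\gamma re^{2\lambda}(\rho+\gamma p),
\end{equation}
where $'=\partial_r$. We call these \emph{Newtonian units}.

\begin{proof}[Proof of Corollary \ref{cor} assuming Theorem \ref{thm:stab}]
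Use Newtonian units with $\gamma=\kappa$ and length unit $\ell=\kappa^{-(2k+1)/4}$, so that the unit of $f$ is $\kappa^k$. With $\kappa y=\ln E_0-\mu$, the steady state is determined by
\[
f_\kappa=\kappa^{-k}\Phi\big(1-e^{-\kappa y}\sqrt{1+\kappa|v|^2}\big),\qquad y'=-\frac{m/r^2+4\pi\kappa rp}{1-2\kappa m/r},\qquad y(0)=1 .
\]
This is the standard construction \cite{RaR}. By the layer cake formula, $\rho$ and $p$ are locally Lipschitz functions of $y$, so there is a unique solution as long as $2\kappa m/r$ stays below $1$.

Since $y\le1$, the function $f_\kappa$ is bounded uniformly for small $\kappa$ and vanishes for $|v|>2$. As a function of $y\in(-\infty,1]$, the density $\rho$ is monotone and converges pointwise, hence uniformly, to $cy_+^n$ as $\kappa\to0$, where $c>0$ and $n=k+3/2$. On any bounded interval, $y$ therefore exists for small $\kappa$ and is bounded in $C^1$. It converges uniformly to the unique solution of the Lane--Emden problem
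\[
y'=-\frac{4\pi c}{r^2}\int_0^rs^2y_+^n\,ds,\qquad y(0)=1 .
\]
As $n<5$, this solution is negative at some finite radius $r_1$ \cite[Chapter IV]{Ch}. Thus, for small $\kappa$, the function $f_\kappa$ is supported in $\{r\le r_1\}$ and its mass is bounded below. The exterior is a Schwarzschild region, and $E_0$ is fixed by $\mu(\infty)=0$.

In the original units we have shown that
\[
F_\kappa\lesssim\kappa^k,\qquad R_\kappa\lesssim\ell,\qquad P_\kappa\le2\sqrt\kappa,\qquad M_\kappa\gtrsim\ell\kappa .
\]
Hence \eqref{eq:regime} holds for small $\kappa$, with $A$ depending only on $\Phi$ and $\Lambda$.
\end{proof}

\section{Conditional stability}\label{sec:cond}

\subsection{Outline of the proof of Proposition \ref{prop:cond}}

In this section we work in Newtonian units. Constants depend only on $A$ and $B$, and $\gamma$ is small in terms of them. Let $\calK$ be the class of compactly supported, spherically symmetric, measurable functions $f$ with
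\[
0\le f\le A,\qquad f=0\ \text{ for }|v|>B,\qquad M[f]\le25A .
\]
Since $\sqrt2\,(4\pi/3)^2<25$, the hypotheses of Proposition \ref{prop:cond} give $f_*,f(t)\in\calK$. Moreover, $f_*$ vanishes for $r>1$ and $M_*\ge1/A$. Every $f\in\calK$ satisfies
\begin{equation}\label{eq:basic}
m\le C\min(r^3,1),\qquad |\lambda|+|\mu|\le C\gamma,\qquad \iint(1+r^{-2})f\,dx\,dv\le C .
\end{equation}

The conserved measure in \eqref{eq:casimir} depends on $f$. To remove this dependence we pass to the canonical momentum
\[
\xi=T_\lambda v:=v+(e^\lambda-1)w\frac xr,\qquad g(x,\xi):=f(x,v),\qquad d\xi=e^\lambda dv .
\]
Then $g=0$ for $|\xi|>2B$ and $N=\iint g$. With $\xi_r=x\cdot\xi/r=e^\lambda w$ and $a=m/r$, we have $|v|^2=|\xi|^2-2\gamma a\xi_r^2$. Starred quantities are built in the same way from $f_*$ and $\lambda_*$. The binding energy $H$ and the particle energy $\calE$ of the steady state are defined by
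\[
H[f]=\frac{M[f]-N[f]}\gamma,\qquad 1+\gamma\calE(x,\xi)=e^{\mu_*}\sqrt{1+\gamma|\xi|^2-2\gamma^2a_*\xi_r^2}\, .
\]

We decompose $g$ and $g_*$ into the patches
\[
\Omega_\alpha=\{g>\alpha\},\qquad \Omega_\alpha^*=\{g_*>\alpha\},\qquad 0<\alpha<A .
\]
By \eqref{eq:steady}, up to a null set, $\Omega_\alpha^*=\{\calE<\calE_\alpha\}$ with $\calE_\alpha$ non-increasing in $\alpha$. When the patch is null we take $\calE_\alpha=\min\calE$. At fixed $x$, the minimum of $\calE$ is $(e^{\mu_*(r)}-1)/\gamma$, which is non-decreasing in $r$. Since $f_*=0$ for $r>1$, we get $\calE_\alpha\le(e^{\mu_*(1)}-1)/\gamma$. Also $\mu_*(2)-\mu_*(1)\ge\gamma M_*/2$ by \eqref{eq:scaled}. Therefore
\begin{equation}\label{eq:gap}
-C\le\calE_\alpha<0,\qquad\qquad \calE\ge\calE_\alpha+c_0\quad\text{for }r\ge2,\qquad c_0:=\frac1{4A}.
\end{equation}
We measure the distance to the steady state, and the failure to be a rearrangement of it, by
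\[
d[f]=\int_0^Ad_\alpha\,d\alpha,\quad d_\alpha=\iint_{\Omega_\alpha\triangle\Omega_\alpha^*}|\calE-\calE_\alpha|\,dx\,d\xi,\qquad \Delta[f]=\int_0^A\big||\Omega_\alpha|-|\Omega_\alpha^*|\big|\,d\alpha .
\]
Since $d_\alpha=\iint(\calE-\calE_\alpha)(\one_{\Omega_\alpha}-\one_{\Omega_\alpha^*})$, the layer cake formula gives
\begin{equation}\label{eq:d}
d[f]=\iint\calE\,(g-g_*)\,dx\,d\xi-\int_0^A\calE_\alpha\big(|\Omega_\alpha|-|\Omega_\alpha^*|\big)\,d\alpha .
\end{equation}

The key result of this section is the following. For $\Delta=0$, it says that $f_*$ is a strict local minimizer of the mass among its rearrangements in $\calK$.

\begin{proposition}\label{prop:key}
There is $d_0>0$ such that, for small $\gamma$ and all $f\in\calK$,
\begin{gather}
\nrm{f-f_*}_{L^1}+\gamma^{-1}\big(\nrm{\lambda-\lambda_*}_{L^\infty}+\nrm{\mu-\mu_*}_{L^\infty}\big)\le C\,d[f]^{1/2},\label{eq:key1}\\
d[f]+\Delta[f]+|H[f]-H[f_*]|\le C\nrm{f-f_*}_{L^1},\label{eq:key2}\\
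H[f]-H[f_*]\ge\tfrac1{10}\,d[f]-C\Delta[f]\qquad\text{if }d[f]\le d_0.\label{eq:key3}
\end{gather}
\end{proposition}

We deduce Proposition \ref{prop:cond} in \S\ref{subsec:proofcond}. In \S\ref{subsec:expand} we show that, up to small errors, $H[f]-H[f_*]$ equals $d[f]$ minus the Newtonian field energy of the perturbation. It then remains to bound this field energy by a fraction of $d[f]$. For that purpose we compare each patch with one bounded by a graph (\S\ref{subsec:reduce}) and estimate the resulting quadratic form (\S\ref{subsec:spectral}).

\subsection{Proof of conditional stability}\label{subsec:proofcond}

\begin{proof}[Proof of Proposition \ref{prop:cond} assuming Proposition \ref{prop:key}]
Let $\delta_0=\nrm{f_0-f_*}_{L^1}$ and $d(t)=d[f(t)]$. In view of \eqref{eq:key1} and $1/A\le M_*\le25A$, it is enough to prove $d(t)\le C\delta_0$. As $d$ is bounded on $\calK$, we may assume that $\delta_0$ is small.

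By \S\ref{subsec:EV}, the quantities $H$, $|\Omega_\alpha|$ and $\Delta$ are constant in time. In particular, $d(t)$ is continuous by \eqref{eq:d}. Applying \eqref{eq:key2} at $t=0$ gives $d(0)<d_0$. As long as $d(t)\le d_0$, \eqref{eq:key3} and \eqref{eq:key2} give
\[
d(t)\le10\big(H[f_0]-H[f_*]+C\Delta[f_0]\big)\le C\delta_0\le d_0/2 .
\]
By continuity, this bound holds on all of $[0,T)$.
\end{proof}

\subsection{Expansion of the mass}\label{subsec:expand}

Fix $f\in\calK$ and write $d=d[f]$, $\delta g=g-g_*$, $\delta m=m-m_*$ and $\delta a=\delta m/r$. Set
\[
\delta n(r)=\iint_{|x|<r}\delta g,\qquad D(r)=\iint_{|x|<r}|\delta g|,\qquad S=\int_0^\infty\frac{(\delta n)^2}{r^2}\,dr,\qquad X=\nrm{\delta g}_{L^1}+\int_0^\infty\frac D{r^2}\,dr .
\]
Since $D\le C\min(r^3,1)$, we have $X\le C$. Also $S\le\nrm{\delta g}_{L^1}X$. In canonical variables, the definition of $m$ becomes
\begin{equation}\label{eq:m}
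m(r)=\iint_{|x|<r}h(a)\,g\,dx\,d\xi,\qquad h(a):=\sqrt{1-2\gamma a}\,\sqrt{1+\gamma|\xi|^2-2\gamma^2a\xi_r^2}\, ,
\end{equation}
where $a$ is evaluated at $|x|$. For $0\le a\le C$ and $|\xi|\le2B$,
\begin{equation}\label{eq:h}
h=1+O(\gamma),\qquad \partial_ah=-\gamma+O(\gamma^2),\qquad \partial_a^2h=O(\gamma^2).
\end{equation}

\begin{lemma}\label{lem:compare}
We have $|\delta m|\le2D$ and $|\delta m-\delta n|\le C\gamma D$. Moreover,
\[
\tfrac12\nrm{\delta g}_{L^1}\le\nrm{f-f_*}_{L^1}\le2\nrm{\delta g}_{L^1},\qquad \nrm{\lambda-\lambda_*}_{L^\infty}+\nrm{\mu-\mu_*}_{L^\infty}\le C\gamma X .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:m}, \eqref{eq:h} and \eqref{eq:basic},
\[
|\delta m-\delta n|(r)=\Big|\iint_{|x|<r}(h(a_*)-1)\,\delta g+(h(a)-h(a_*))\,g\Big|\le C\gamma D(r)+C\gamma\sup_{[0,r]}|\delta m| .
\]
As $|\delta n|\le D$ and $D$ is non-decreasing, the first two claims follow.

Let $\tilde f(x,v)=g_*(x,T_\lambda v)$, so that $\nrm{e^\lambda(f-\tilde f)}_{L^1}=\nrm{\delta g}_{L^1}$. The function $\tilde f$ is obtained from $f_*$ by replacing $w$ with $e^{\lambda-\lambda_*}w$. Since $f_*$ is non-increasing in $|w|$, the difference $\tilde f-f_*$ has one sign for each $x$. Hence
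\[
\nrm{\tilde f-f_*}_{L^1}=\iint|e^{\lambda_*-\lambda}-1|\,f_*\le C\gamma\iint\frac{|\delta m|}rf_*\le C\gamma\nrm{\delta g}_{L^1},
\]
which proves the equivalence of the two norms.

Finally, $|\delta a|\le2D(r)/r\le2\int_r^\infty Ds^{-2}ds\le2X$, which bounds $\lambda-\lambda_*$. The formula $p=\int e^{-3\lambda}\xi_r^2E^{-1}g\,d\xi$ gives $|p-p_*|\le C\int|\delta g|\,d\xi+C\gamma X\rho_*$. Since $\int_0^\infty D'r^{-1}dr=\int_0^\infty Dr^{-2}dr$, it follows that $\int_0^\infty r|p-p_*|\,dr\le CX$. Integrating the equation for $\mu'$ in \eqref{eq:scaled} now bounds $\mu-\mu_*$.
\end{proof}

\begin{lemma}\label{lem:expand}
We have
\[
\Big|H[f]-H[f_*]-\iint\calE\,\delta g+\frac S2\Big|\le C\gamma\nrm{\delta g}_{L^1}X .
\]
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:m}, we find for almost every $r$ that
\[
\delta m'=4\pi r^2\int\big(h(a_*)\,\delta g+\partial_ah(a_*)\,g_*\,\delta a+\mathcal R\big)\,d\xi,
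\]
where
\[
\mathcal R=\partial_ah(a_*)\,\delta a\,\delta g+\big(h(a)-h(a_*)-\partial_ah(a_*)\,\delta a\big)g .
\]
In the variable $v=T_{\lambda_*}^{-1}\xi$ we have $\partial_ah(a_*)=-\gamma e^{\lambda_*}(E+\gamma w^2/E)$. By \eqref{eq:scaled}, the middle term in $\delta m'$ therefore equals
\[
-4\pi\gamma re^{2\lambda_*}(\rho_*+\gamma p_*)\,\delta m=-(\lambda_*+\mu_*)'\,\delta m .
\]
We multiply by $e^{\lambda_*+\mu_*}$, which equals $1$ for $r\ge1$, and integrate. Since $e^{\lambda_*+\mu_*}h(a_*)=1+\gamma\calE$, we obtain the identity
\[
H[f]-H[f_*]=\iint\calE\,\delta g+\frac1\gamma\iint e^{\lambda_*+\mu_*}\mathcal R .
\]
By \eqref{eq:h} and Lemma \ref{lem:compare},
\[
\Big|\frac1\gamma e^{\lambda_*+\mu_*}\mathcal R+\frac{\delta n}r\,\delta g\Big|\le C\gamma\Big(\frac Dr|\delta g|+\frac{D^2}{r^2}g\Big).
\]
Integration by parts in $r$ gives $\iint r^{-1}\delta n\,\delta g=S/2$ and $\iint r^{-1}D|\delta g|=\frac12\int_0^\infty D^2r^{-2}dr\le\nrm{\delta g}_{L^1}X$. Lastly, $\iint r^{-2}D^2g\le C\nrm{\delta g}_{L^1}^2$ by \eqref{eq:basic}.
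\end{proof}

\subsection{Reduction to patches bounded by graphs}\label{subsec:reduce}

We first compute the sections of the sublevel sets of $\calE$. Let
\[
\varrho(y)=\frac{4\pi}3(2y_+)^{3/2},\qquad U(r)=-\int_r^\infty\frac{m_*(s)}{s^2}\,ds .
\]
For $s$ in a fixed bounded interval,
\[
\calV(r,s):=\big|\{\xi:\calE(x,\xi)<s\}\big|=e^{\lambda_*}\varrho(Y(r,s)),\qquad Y(r,s):=\frac{e^{-2\mu_*}(1+\gamma s)^2-1}{2\gamma}.
\]
By \eqref{eq:scaled} we have $\mu_*=\gamma U+O(\gamma^2)$. Hence $|Y-(s-U)|\le C_1\gamma$ for some $C_1$, and $\partial_sY=1+O(\gamma)$. Put
\[
y_\alpha(r)=\calE_\alpha-C_1\gamma-U(r)\le Y(r,\calE_\alpha).
\]
Since $\varrho'$ is H\"older continuous with exponent $1/2$,
\begin{equation}\label{eq:V}
0\le\partial_s\calV(r,\calE_\alpha+s)\le\varrho'(y_\alpha)+C(\gamma+|s|)^{1/2}\le C\qquad\text{for }|s|\le1 .
\end{equation}
The layer cake formula also gives
\begin{equation}\label{eq:rho}
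\rho_*(r)=\int_0^A\int_{|v|^2<2Y(r,\calE_\alpha)}E\,dv\,d\alpha\ge\int_0^A\varrho(y_\alpha(r))\,d\alpha .
\end{equation}
Thus $\rho_*$ is continuous and non-increasing. It is positive wherever some $y_\alpha$ is positive.

\begin{lemma}\label{lem:X}
We have $X\le C\sqrt d$.
\end{lemma}

\begin{proof}
Let $\zeta_\alpha(x)$ be the measure of the section of $\Omega_\alpha\triangle\Omega_\alpha^*$ over $x$. By \eqref{eq:V}, there is $C_2$ such that $|\{\xi:|\calE-\calE_\alpha|<s\}|\le C_2s$ for $0\le s\le1$. Enlarging $C_2$, we also have $\zeta_\alpha\le C_2$. With $s=\zeta_\alpha/(2C_2)$, we see that $|\calE-\calE_\alpha|\ge s$ on at least half of the section. Hence $\int\zeta_\alpha^2\,dx\le4C_2d_\alpha$. Since $\int|\delta g|\,d\xi=\int_0^A\zeta_\alpha\,d\alpha$, the Cauchy--Schwarz inequality gives $D(r)\le Cr^{3/2}\sqrt d$.

By \eqref{eq:gap}, $\iint_{r\ge2}|\delta g|\le d/c_0$. As $d\le C$, we conclude that $D\le C\sqrt d\,\min(r^{3/2},1)$, and the lemma follows.
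\end{proof}

Let $\psi(r)=\int_r^\infty\delta n(s)s^{-2}ds$. Then $\psi\in C^1([0,\infty))$ and
\begin{equation}\label{eq:psi}
\nrm\psi_{L^\infty}\le X,\qquad \iint\psi\,\delta g=\int_0^\infty r^2(\psi')^2\,dr=S .
\end{equation}

\begin{lemma}[Reduction]\label{lem:reduce}
Suppose that $2X<c_0$. For each $\alpha\in(0,A)$ and each constant $c$ with $|c|\le X$,
\[
d_\alpha\ge\iint(\psi-c)(\one_{\Omega_\alpha}-\one_{\Omega_\alpha^*})-\frac12\int\varrho'(y_\alpha)(\psi-c)^2\,dx-C(\gamma+X)^{1/2}X^2 .
\]
\end{lemma}

\begin{proof}
Put $\theta=\psi-c$, so that $|\theta|\le2X$. Among all sets, the integral of $\calE-\calE_\alpha-\theta$ is smallest over the patch $\tilde\Omega=\{\calE<\calE_\alpha+\theta(r)\}$. Therefore
\begin{align*}
d_\alpha-\iint\theta\,(\one_{\Omega_\alpha}-\one_{\Omega_\alpha^*})&\ge\iint(\calE-\calE_\alpha-\theta)(\one_{\tilde\Omega}-\one_{\Omega_\alpha^*})\\
&=-\int\!\!\int_0^{\theta}(\theta-s)\,\partial_s\calV(r,\calE_\alpha+s)\,ds\,dx .
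\end{align*}
The inner integral vanishes for $r\ge2$ by \eqref{eq:gap}. For $r<2$ we apply \eqref{eq:V}.
\end{proof}

\subsection{The spectral gap}\label{subsec:spectral}

The constant $c$ in Lemma \ref{lem:reduce} may be chosen separately for each patch. This freedom, which reflects the conservation of every $|\Omega_\alpha|$, yields the following bound.

\begin{lemma}\label{lem:antonov}
For each $\alpha\in(0,A)$ there is a constant $c$ with $|c|\le\nrm\psi_{L^\infty}$ and
\[
\int\varrho'(y_\alpha)(\psi-c)^2\,dx\le\frac34J_\alpha,\qquad J_\alpha:=\int_{\{y_\alpha>0\}}r^2(\psi')^2\,\frac{\varrho(y_\alpha)}{\rho_*}\,dr .
\]
\end{lemma}

\begin{proof}
Write $y=y_\alpha$. We may assume $y(0)>0$. Since $y'=-m_*/r^2<0$ and $y(\infty)<0$, the function $y$ is positive on an interval $[0,r_1)$ and has a simple zero at $r_1$. Let $q=r^2\varrho'(y)$, let $c$ be the mean of $\psi$ on $(0,r_1)$ with respect to $q\,dr$, and set
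\[
z(r)=\int_0^rq\,(\psi-c)\,ds,\qquad I=\int_0^{r_1}q\,(\psi-c)^2\,dr=\int_0^{r_1}\frac{(z')^2}q\,dr .
\]
Then $z(0)=z(r_1)=0$, and we must show that $4\pi I\le\frac34J_\alpha$.

Consider $z_0=r^3\varrho(y)$. Since $3\varrho(y)=2y\varrho'(y)$, we have $z_0'=qb$ with $b=2y-m_*/r$. As $\rho_*$ is non-increasing, $m_*\ge\frac{4\pi}3r^3\rho_*$, and so
\[
-b'=\frac{m_*}{r^2}+4\pi r\rho_*\ge\frac{16\pi}3\,r\rho_* .
\]
Expanding $(z'-zz_0'/z_0)^2\ge0$ gives $(z')^2/q\ge b\,(z^2/z_0)'$. The quotient $z^2/z_0$ is $O(r^3)$ at $0$ and $O((r_1-r)^{3/2})$ at $r_1$. Integrating by parts, we obtain
\[
I\ge\frac{16\pi}3\int_0^{r_1}\frac{\rho_*z^2}{r^2\varrho(y)}\,dr .
\]
By the Cauchy--Schwarz inequality,
\[
I=-\int_0^{r_1}\psi'z\,dr\le J_\alpha^{1/2}\Big(\frac{3I}{16\pi}\Big)^{1/2},
\]
which is the desired bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Estimate \eqref{eq:key1} follows from Lemmas \ref{lem:compare} and \ref{lem:X}.

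Next, $\calE$ is bounded for $|\xi|\le2B$, and $\int_0^A|\Omega_\alpha\triangle\Omega_\alpha^*|\,d\alpha=\nrm{\delta g}_{L^1}$. Thus $d+\Delta\le C\nrm{\delta g}_{L^1}$. Lemma \ref{lem:expand} gives the same bound for $|H[f]-H[f_*]|$, and \eqref{eq:key2} follows from Lemma \ref{lem:compare}.

For \eqref{eq:key3}, take $d_0$ so small that $2X<c_0$. We apply Lemma \ref{lem:reduce} with the constant from Lemma \ref{lem:antonov} and integrate in $\alpha$. By \eqref{eq:rho} and \eqref{eq:psi}, $\int_0^AJ_\alpha\,d\alpha\le S$. Hence
\[
d\ge S-X\Delta-\frac38S-C(\gamma+X)^{1/2}X^2 .
\]
With Lemma \ref{lem:X}, this yields
\[
\frac S2\le\frac45\,d+C\Delta+C(\gamma+\sqrt{d_0})^{1/2}d .
\]
Combining this with Lemma \ref{lem:expand} and \eqref{eq:d}, we arrive at
\[
H[f]-H[f_*]\ge d-C\Delta-\frac S2-C\gamma d\ge\Big(\frac15-C(\gamma+\sqrt{d_0})^{1/2}\Big)d-C\Delta .
\]
This proves \eqref{eq:key3} once $\gamma$ and $d_0$ are small.
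\end{proof}

\section{Propagation of the support condition}\label{sec:global}

We return to the units $G=c=1$. In \S\S\ref{subsec:radial}--\ref{subsec:proofglobal}, $C$ denotes an absolute constant.

\subsection{Outline of the proof}

\noindent\textbf{Attraction.} In proper time, the radius of a particle obeys Newton's equation with an attractive force $\calG$. A particle can therefore gain speed only while it falls, and it is slow when it starts to fall. Each fall can be estimated separately, and errors do not accumulate from one orbit to the next.

\medskip
\noindent\textbf{The far region.} Besides $m/r^2$, the force contains a pressure term. The pointwise bound for this term is of order $1/r$, which is not integrable over a fall from a large radius. We bound it instead by the rate at which matter crosses the particle. Outward crossings reduce the enclosed mass, so they contribute a total derivative. Inward crossings are rare, because we include in the bootstrap that falling particles have radial momentum $O(\eps r^{-1/2})$.

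\medskip
\noindent\textbf{The central region.} If momenta are at most $K\eps$, the bounds on $f$ and $M$ limit the work done in one fall to $CK\eps^2$. This improves $K$ to $C\sqrt K$ and closes the bootstrap.

\subsection{Radial motion of particles}\label{subsec:radial}

Consider a future-directed causal geodesic with affine parameter $\tau\ge0$, and denote $d/d\tau$ by a dot. Put $E=e^\mu\dot t$ and $w=e^\lambda\dot r$, and let $L$ be the conserved square of its angular momentum. Then $E^2=\sigma+w^2+L/r^2$, where $\sigma=1$ for timelike geodesics in proper time and $\sigma=0$ for null geodesics. For $r>0$, the geodesic equations give
\begin{equation}\label{eq:char}
\frac{dr}{dt}=e^{\mu-\lambda}\frac wE,\qquad \frac{dw}{dt}=-w\,\partial_t\lambda-e^{\mu-\lambda}E\,\partial_r\mu+e^{\mu-\lambda}\frac L{r^3E}.
\end{equation}
For $\sigma=1$, these are also the equations of the characteristics of \eqref{eq:EV}, with $L=|x\times v|^2$. Let $u=w/E$. We write $\tilde w,\tilde E,\tilde u$ for the corresponding functions of an integration variable $\tilde v$, and set
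\[
W=\dot r^2+\frac L{r^2},\qquad \Pi=\rho u^2-2ju+p=\int(u-\tilde u)^2\tilde Ef\,d\tilde v\ge0 .
\]
Note that $W\le w^2+L/r^2\le e^{2\lambda}W$.

\begin{lemma}\label{lem:radial}
Along the geodesic, for $r>0$,
\begin{gather}
\ddot r=\frac L{r^3}-\calG,\qquad \dot W=-2\calG\dot r,\qquad \calG:=\frac m{r^2}\Big(\sigma+\frac{3L}{r^2}\Big)+4\pi rE^2\Pi\ge0,\label{eq:radial}\\
\dot m=4\pi r^2e^{-\lambda}E\int(u-\tilde u)\tilde Ef\,d\tilde v .\label{eq:flux}
\end{gather}
\end{lemma}

\begin{proof}
We use \eqref{eq:char}, \eqref{eq:mt}, the equation for $\partial_r\mu$, and $\partial_r\lambda=e^{2\lambda}(4\pi r\rho-m/r^2)$. They give
\[
\ddot r=Ee^{-\mu}\frac d{dt}(e^{-\lambda}w)=8\pi rjwE-\Big(\frac m{r^2}+4\pi rp\Big)E^2-\Big(4\pi r\rho-\frac m{r^2}\Big)w^2+\Big(1-\frac{2m}r\Big)\frac L{r^3}.
\]
Since $E^2-w^2=\sigma+L/r^2$, this is the first identity in \eqref{eq:radial}, and the second follows from it. Finally, \eqref{eq:mt} gives $\dot m=4\pi r^2e^{-\lambda}E(\rho u-j)$, which is \eqref{eq:flux}.
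\end{proof}

We call a maximal interval on which $\dot r<0$ a \emph{fall}. Lemma \ref{lem:radial} has two consequences.
\begin{itemize}
\item[(a)] $W$ is non-increasing on intervals where $\dot r\ge0$. Thus $W(\tau)$ is at most the larger of $W(0)$ and the supremum of $W$ over the times in $[0,\tau]$ which belong to a fall.
\item[(b)] If a fall starts at $\tau_0>0$, then $\dot r=0$ and $\ddot r\le0$ at $\tau_0$. Hence $W=L/r^2\le r\calG$ at that time.
\end{itemize}
Both statements remain true for radial geodesics passing through the center. Such passages are isolated, each of them ends a fall, and $W$ is continuous there.

\subsection{The bootstrap}

Let $f_0$ be as in Theorem \ref{thm:global}. The scaling $f\mapsto\ell^2f(\ell t,\ell x,v)$ preserves \eqref{eq:EV}, the number $\eps$, and the conclusions of the theorem. We may therefore assume $RP=\eps$, so that $R\ge1$. Then
\begin{equation}\label{eq:norm}
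f\le\eps^{-1},\qquad M\le25\eps^2,\qquad L\le\eps^2\ \text{ on }\operatorname{supp}f,
\end{equation}
and these bounds are preserved in time. On $\operatorname{supp}f_0$ we have $|v|\le\eps/R\le\eps\min(1,1/r)$. In particular $m/r\le C\eps^2$ initially, so the local theory applies. With $w_-=\max(-w,0)$, define the continuous function
\[
Q(t)=\sup_{\operatorname{supp}f(t)}\max\big(|v|,\ \sqrt r\,w_-\big),\qquad Q(0)\le\eps .
\]

Let $K\ge2$ be a constant to be chosen; the constants $C$ will not depend on it. We take $\eps$ so small that $K^5\eps^2$ is below a small absolute constant, and assume for some $T<T_{\max}$ the

\medskip
\noindent\textbf{Bootstrap hypothesis.} $Q(t)\le V:=K\eps$ for all $t\in[0,T]$.

\medskip
\noindent Together with \eqref{eq:norm}, it gives
\begin{equation}\label{eq:apriori}
\rho\le CK^3\eps^2,\qquad m\le C\eps^2\min(K^3r^3,1),\qquad m/r\le CK\eps^2 .
\end{equation}
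In particular, $V\le1/2$, and on the support we have $Ee^\lambda\le2$ and $1+3L/r^2\le2$. In the next two lemmas we follow, for $t\in[0,T]$, a characteristic in the support with $L>0$. It stays away from the center, because $L/r^2\le V^2$.

\begin{lemma}\label{lem:far}
At any time when $\dot r<0$ and $r\ge1$, we have $|\dot r|\le C\eps r^{-1/2}$.
\end{lemma}

\begin{proof}
Let $\tau_0$ be the start of the current fall. From $\tau_0$ up to the time in question, $r\ge1$ and $u\le0$. Consider the unsigned flux of mass across the particle,
\[
\mathcal J=4\pi r^2e^{-\lambda}E\int|u-\tilde u|\,\tilde Ef\,d\tilde v .
\]
Since $|u-\tilde u|\le2V$ on the support,
\[
4\pi rE^2\Pi\le\frac{2VEe^\lambda}r\,\mathcal J\le\frac{4V}r\,\mathcal J .
\]
We have $|u-\tilde u|=-(u-\tilde u)+2(u-\tilde u)_+$, and $(u-\tilde u)_+\tilde E\le\tilde w_-$ because $u\le0$. On the support, the tangential part of $\tilde v$ lies in a disc of area $\pi\eps^2/r^2$, and $\tilde w_-\le V/\sqrt r$. So \eqref{eq:flux} and \eqref{eq:norm} give
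\[
\mathcal J\le-\dot m+Cr^2\int\tilde w_-f\,d\tilde v\le-\dot m+\frac{C\eps V^2}r .
\]
Using $V^3\le\eps$ and $m\le25\eps^2$, we conclude that
\begin{equation}\label{eq:Gfar}
\calG\le\frac{C\eps^2}{r^2}-\frac{4V\dot m}r .
\end{equation}

To absorb the last term, we introduce the corrected speed
\[
Z=-\dot r-\frac{4V(M-m)}r\le|\dot r| .
\]
Since $m\le M$ and $\dot r\le0$, \eqref{eq:radial} and \eqref{eq:Gfar} imply
\[
\dot Z=\calG-\frac L{r^3}+\frac{4V\dot m}r+\frac{4V(M-m)\dot r}{r^2}\le\frac{C\eps^2}{r^2}.
\]
It follows that
\[
\frac d{d\tau}(Z_+)^2\le\frac{C\eps^2|\dot r|}{r^2}=C\eps^2\frac d{d\tau}\frac1r .
\]
If $\tau_0>0$, then $Z_+(\tau_0)=0$. If $\tau_0=0$, then $Z_+(\tau_0)^2\le\eps^2/r(\tau_0)\le\eps^2/r$. In both cases $(Z_+)^2\le C\eps^2/r$, and therefore $|\dot r|\le Z_++4VM/r\le C\eps r^{-1/2}$.
\end{proof}

\begin{lemma}\label{lem:near}
For all $t\in[0,T]$ we have $W\le CK\eps^2$.
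\end{lemma}

\begin{proof}
Since $W(0)\le\eps^2$, by (a) it suffices to consider a time $\tau$ during a fall. If $r(\tau)\ge1$, then $W\le C\eps^2$ by Lemma \ref{lem:far} and $L\le\eps^2$.

Suppose that $r(\tau)<1$. By \eqref{eq:apriori}, $\Pi\le4V^2\rho\le CK^5\eps^4\le C\eps^2$. Thus for $r\le1$ the force has a majorant independent of time:
\[
\calG\le\Gamma(r):=C\eps^2\big(\min(K^3r,r^{-2})+r\big),\qquad \sup_{r\le1}r\Gamma(r)+\int_0^1\Gamma\,dr\le CK\eps^2 .
\]
Let $\tau_1$ be the time at which the current fall crosses $r=1$, or its starting time if it starts in $\{r\le1\}$. Then $W(\tau_1)\le CK\eps^2$, by the previous case, by (b), or by the initial bound. Since $r$ is monotone on $[\tau_1,\tau]$, \eqref{eq:radial} yields
\[
W(\tau)\le W(\tau_1)+2\int_0^1\Gamma\,dr\le CK\eps^2 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:global}}\label{subsec:proofglobal}

\begin{proof}
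\noindent\underline{Step 1: Global existence.} Points with $L>0$ are dense in $\operatorname{supp}f_0$, since $\{f_0>0\}$ is open. Under the bootstrap hypothesis, Lemmas \ref{lem:far} and \ref{lem:near} therefore give $Q\le C_3\sqrt K\,\eps$ on $[0,T]$, with an absolute constant $C_3\ge1$. We fix $K=4C_3^2$, and then $\eps_0$. The hypothesis improves to $Q\le K\eps/2$, so by continuity it holds on $[0,T_{\max})$. The continuation criterion in \S\ref{subsec:EV} gives $T_{\max}=\infty$.

\medskip
\noindent\underline{Step 2: The metric.} Now $K$ is an absolute constant. The momentum support at radius $r$ has volume at most $2V\pi\eps^2/r^2$. Together with \eqref{eq:norm} and \eqref{eq:apriori}, this gives
\begin{equation}\label{eq:final}
\rho\le C\eps^2\min(1,r^{-2}),\qquad m\le C\eps^2\min(r^3,1).
\end{equation}
Hence $0\le\lambda\le C\eps^2$. Since $p\le\rho$ and $4\pi\int_1^\infty r\rho\,dr\le M$, we also obtain $-C\eps^2\le\mu\le0$.

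\medskip
\noindent\underline{Step 3: Completeness.} Take a future-directed causal geodesic starting at time $t_0$ and radius $r_0$. If it stays at the center, then $E=1$. Otherwise, $\Pi\le4\rho$ and \eqref{eq:final} give
\[
\calG\le\frac{C\eps^2(1+W)}{1+r}.
\]
By (b), if $\eps_0$ is small, then $W\le1$ at the start of any fall with $\tau_0>0$. During a fall,
\[
\frac d{d\tau}\ln(1+W)\le\frac{C\eps^2|\dot r|}{1+r}.
\]
Moreover $r\le r_0+t-t_0$, because $|dr/dt|\le1$. Taking $C\eps_0^2\le1$ and using (a), we get $E^2\le C'(1+t-t_0)$, with $C'$ depending on the geodesic. The geodesic thus extends to all $t\ge t_0$, and its affine length $\int^\infty e^\mu E^{-1}dt$ is infinite. Past completeness follows by time reversal.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stab}}

\begin{proof}
By \eqref{eq:regime}, $\eps=P+FR^2P^2\le(1+A)P$. If $P_0\le\eps_0/(1+A)$, Theorem \ref{thm:global} shows that the solution is global and causally geodesically complete. It also shows that \eqref{eq:support} holds with $T=\infty$ and $B=\max(1,C_0(1+A))$. This $B$ depends only on $A$. After decreasing $P_0$, Proposition \ref{prop:cond} gives \eqref{eq:main} for $t\ge0$. Since $f_*$ is even in $v$, time reversal gives it for $t\le0$.
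\end{proof}

\end{document}
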